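\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\EE}{\mathbf E}
\newcommand{\PP}{\mathbf P}
\newcommand{\GFF}{\mathrm{GFF}}
\newcommand{\SG}{\mathrm{SG}}
\newcommand{\eps}{\epsilon}
\newcommand{\cT}{\mathcal T}
\newcommand{\cB}{\mathcal B}
\DeclareMathOperator{\He}{Hess}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\cov}{Cov}
\DeclareMathOperator{\osc}{osc}

\title{The sine-Gordon model up to $8\pi$: coupling and extreme values}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $\beta\in(0,8\pi)$ and every real activity, we prove that the massive lattice sine-Gordon field on the two dimensional torus converges, and we couple it to the Gaussian free field so that the difference is H\"older continuous. Such a coupling was known for $\beta<6\pi$.
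Following the treatment of the Liouville model by Hofstetter and Zeitouni, we control the Polchinski flow by a correlation inequality rather than by an expansion. An inequality of Ginibre type shows that the Hessian of the renormalised potential is largest at a constant field, and periodicity turns this one-sided bound into a two-sided one.

As a consequence, in the whole subcritical range the centred maximum converges to a randomly shifted Gumbel law and the extremal process converges to a Cox process.
\end{abstract}

\section{Introduction}

\subsection{Model and main results}

The massive sine-Gordon field on the unit torus $\Omega=\mathbb T^2$ is the Gaussian free field perturbed by the interaction $z\int\cos(\sqrt\beta\phi_x)\,dx$. The free field is a distribution, so this interaction has to be regularised and renormalised.

For $1/\eps\in\mathbb N$ let $\Omega_\eps=\Omega\cap\eps\mathbb Z^2$ and $X_\eps=\R^{\Omega_\eps}$, and write $\int f=\eps^2\sum_{x\in\Omega_\eps}f_x$. Let $\Delta$ be the lattice Laplacian with mesh $\eps$, and let $\nu^{\GFF_\eps}$ be the centred Gaussian measure with covariance $(-\Delta+1)^{-1}$. For $\beta>0$ and $z\in\R$, the regularised sine-Gordon measure is
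\begin{equation}\label{e:model}
\nu^{\SG_\eps}(d\phi)\propto\exp\Big[z\,\eps^{-\beta/4\pi}\int\cos(\sqrt\beta\phi)\Big]\nu^{\GFF_\eps}(d\phi).
\end{equation}
The model is subcritical when
\[
\kappa=2-\frac{\beta}{4\pi}>0,
\]
that is, when $\beta<8\pi$.

Our first result is the existence of the continuum limit, together with a coupling to the free field, in this entire range and with no smallness assumption on $z$. Lattice fields are viewed as distributions on $\Omega$ by trigonometric interpolation. The norm $\|\cdot\|_{C^\gamma(\Omega_\eps)}$ is the supremum norm plus the $\gamma$-H\"older seminorm over lattice points.

\begin{theorem}\label{t:main}
Let $\beta\in(0,8\pi)$ and $z\in\R$. Let $\gamma=\kappa$ if $\beta>4\pi$, and let $\gamma\in(0,1)$ be arbitrary otherwise. On one probability space there are fields $\Phi^{\SG_\eps}\sim\nu^{\SG_\eps}$ and $\Phi^{\GFF_\eps}\sim\nu^{\GFF_\eps}$ whose differences $\Phi^{\Delta_\eps}=\Phi^{\SG_\eps}-\Phi^{\GFF_\eps}$ satisfy, for some $c>0$,
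\begin{equation}\label{e:main}
\sup_\eps\E\exp\big(c\|\Phi^{\Delta_\eps}\|_{C^\gamma(\Omega_\eps)}^2\big)<\infty .
\end{equation}
Moreover, there are a continuum free field $\Phi^{\GFF}$ and a random function $\Phi^\Delta\in C^\gamma(\Omega)$, obeying the same bound, such that as $\eps\to0$
\[
\max_{\Omega_\eps}|\Phi^{\Delta_\eps}-\Phi^\Delta|\to0,\qquad
\Phi^{\SG_\eps}\to\Phi^{\GFF}+\Phi^\Delta\quad\text{in }H^{-a}(\Omega)\text{ for all }a>0,
\]
both in probability.
\end{theorem}

The coupling determines the extreme values. Let
\[
\alpha=\sqrt{8\pi},\qquad m_\eps=\frac1{\sqrt{2\pi}}\Big(2\log\frac1\eps-\frac34\log\log\frac1\eps\Big),
\]
and record the local maxima of $\phi\in X_\eps$ in the point measure
\[
\eta_r^\eps(\phi)=\sum_{x\in\Omega_\eps}\mathbf 1\Big\{\phi_x=\max_{|y-x|\le r}\phi_y\Big\}\,\delta_{(x,\phi_x-m_\eps)},\qquad \eta^\eps=\eta^\eps_{\sqrt\eps}.
\]
Given a random finite measure $Z$ on $\Omega$, we write $\mathrm{Cox}(Z)$ for the point process on $\Omega\times\R$ which, conditionally on $Z$, is Poisson with intensity $Z(dx)\otimes e^{-\alpha h}dh$.

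\begin{theorem}\label{t:max}
Let $\beta\in(0,8\pi)$ and $z\in\R$. There is a random measure $Z^{\SG}$ with $0<Z^{\SG}(\Omega)<\infty$ a.s.\ such that $\eta^\eps(\Phi^{\SG_\eps})\to\mathrm{Cox}(Z^{\SG})$ in law for the vague topology. Moreover,
\[
\max_{\Omega_\eps}\Phi^{\SG_\eps}-m_\eps\to\frac1\alpha X+\frac1\alpha\log\frac{Z^{\SG}(\Omega)}{\alpha}
\]
in law, where $X$ is a standard Gumbel variable independent of $Z^{\SG}$.
\end{theorem}

The proof gives $Z^{\SG}=e^{\alpha\Phi^\Delta}Z^{\GFF}$, where $Z^{\GFF}$ is the corresponding measure for the free field.

\subsection{Literature and further directions}

The model was constructed for $\beta<4\pi$ by Fr\"ohlich \cite{F}. Between $4\pi$ and $8\pi$ lies an infinite sequence of thresholds $4\pi,6\pi,\dots$, and at each of them a new term of the partition function diverges. Ultraviolet stability in this range was studied by multiscale expansions in \cite{BGN,NRS}, and Dimock and Hurd \cite{DH} treated all $\beta<8\pi$ at small activity. The associated stochastic PDE is locally well-posed for all $\beta<8\pi$ \cite{CHS}. A non-perturbative construction of the measure in the full range, even in finite volume, is listed as open in \cite{V}.

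The closest earlier results are those of Bauerschmidt and Hofstetter \cite{BH} on the coupling and the maximum, and of Hofstetter \cite{H} on the extremal process. They give Theorems \ref{t:main} and \ref{t:max} for $\beta<6\pi$, with a deterministic bound in place of \eqref{e:main}. They rest on the expansion of the Polchinski flow from \cite{BK,BB}. The approaches of \cite{LRV,GM} also stop at $6\pi$ in two dimensions.

There is a heuristic reason for this threshold. Dipoles of size $r$ contribute $z^2r^{3-\beta/2\pi}$ to the supremum over all fields of the gradient of the renormalised potential. This is summable over small scales only if $\beta<6\pi$. Their contribution to the Hessian is $z^2r^{4-\beta/2\pi}$, which is summable up to $8\pi$.

Very recently, Radu \cite{R} followed the Polchinski flow for all $\beta<8\pi$ and proved a log-Sobolev inequality uniform in the lattice spacing. The observation that spatial differences control the curvature of the shift-invariant part of the interaction appears there, and our Lemma \ref{l:neutral} is a version of it. We treat the oscillating part differently and use no result of \cite{R}. To our knowledge, Theorems \ref{t:main} and \ref{t:max} are new for $\beta\in[6\pi,8\pi)$. For the marginal case $\beta=8\pi$, see \cite{Bh}.

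Our strategy comes from the work of Hofstetter and Zeitouni \cite{HZ} on the Liouville model. They reach the full subcritical range by noting that the Polchinski flow has a sign, and that the FKG inequality bounds it at every field by a much simpler quantity. The cosine is not monotone, so that argument is not available here. A sign nevertheless survives one derivative higher: for $z\ge0$,
\begin{equation}\label{e:sign}
\He v_t(\psi)\le\He v_t(0)\qquad\text{for all fields }\psi .
\end{equation}
This follows from Ginibre's duplication of variables \cite{G}, which Fr\"ohlich and Park \cite{FP} applied to the sine-Gordon model. We use it in the form found by Regev and Stephens-Davidowitz \cite{RS} for Gaussians on lattices. A comparison in the opposite direction, from the GHS inequality, is used for the hierarchical sinh-Gordon model in \cite{ABHZ}.

On constant fields the flow is, up to second order errors, the heat equation on a circle. The inequality \eqref{e:sign} carries the resulting upper bound to all fields. A lower bound then follows, because a periodic function whose derivative is bounded above has bounded oscillation. No expansion and no large field analysis are needed. The convergence as $\eps\to0$ is derived from this a priori estimate by a probabilistic version of the usual power counting for charged and neutral terms, as in \cite{DH}.

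We do not take the infinite volume or massless limit, and we do not prove that the exponent $\gamma$ is optimal. It would be interesting to know whether \eqref{e:sign}, which also holds for integer-valued Gaussian fields, gives access to their maximum in the rough phase.

\subsection{Notation}

We use the inner product $(f,g)=\int fg$ on $X_\eps$, with norm $\|\cdot\|_2$. Kernels and the field derivatives $\nabla$ and $\He$ are taken with respect to it, and Hessians are viewed as symmetric bilinear forms. The vector of forward difference quotients is $\partial f$, so that $(f,-\Delta f)=\|\partial f\|_2^2$. Real numbers are identified with constant fields, and $B(x,r)$ is a closed ball in $\Omega_\eps$.

The symbol $\EE_c$ denotes expectation over a centred Gaussian field $\zeta$ with covariance $c$. Constants, including those implicit in $\lesssim$ and $\asymp$, never depend on $\eps$. In Sections \ref{s:statements} and \ref{s:hess} they depend only on $\beta$, unless indicated.

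\section{Renormalised potential: bounds on the Hessian and convergence}

\subsection{Renormalised potential and coupling}

Let $p_t=e^{t\Delta}$, and decompose the covariance of the free field by setting
\[
\dot c_t=e^{-t}p_t,\qquad q_t=\dot c_t^{1/2},\qquad c_t=\int_0^t\dot c_r\,dr .
\]
For $t\in[0,1]$, the length scale and the effective activity are
\[
L_t=\max(\sqrt t,\eps),\qquad \delta_t=|z|L_t^\kappa .
\]
Subcriticality enters through the bound $\int_0^tL_r^{a-2}dr\lesssim_aL_t^a$, valid for $a>0$.

The Gaussian average of the interaction over the scales below $s$ is
\[
V_s(\phi)=-z_s\int\cos(\sqrt\beta\phi),\qquad z_s=z\,\eps^{-\beta/4\pi}e^{-\beta c_s(0,0)/2}.
\]
By \eqref{e:A2}, $|z_s|\asymp\delta_sL_s^{-2}$ for $s\le1$. For $t\ge s$ define
\begin{equation}\label{e:vst}
e^{-v_{s,t}(\psi)}=\EE_{c_t-c_s}\big[e^{-V_s(\psi+\zeta)}\big].
\end{equation}
The renormalised potential of \eqref{e:model} is $v_{0,t}$. The flows started at $s>0$ serve as approximations to it. When $s$ is fixed we write $v_t=v_{s,t}$. This function is even, translation invariant, and $2\pi/\sqrt\beta$-periodic in each coordinate.

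We recall some finite dimensional facts from \cite{BB,BBD}. At fixed $\eps$ they hold for every $\beta$, since $V_s$ is bounded together with all its derivatives. Put
\[
K_t=\He v_t,\qquad b_t=\dot c_t\nabla v_t.
\]
The potential solves the Polchinski equation
\begin{equation}\label{e:pol}
\partial_tv_t=\tfrac12\operatorname{tr}(\dot c_tK_t)-\tfrac12(\nabla v_t,\dot c_t\nabla v_t).
\end{equation}
For $s\le r\le t$, the Markov operators
\[
\PP_{r,t}F(\psi)=e^{v_t(\psi)}\EE_{c_t-c_r}\big[(e^{-v_r}F)(\psi+\zeta)\big]
\]
propagate the linearisation of \eqref{e:pol}. Differentiating \eqref{e:pol} twice therefore gives
\begin{equation}\label{e:duh}
K_t=\PP_{u,t}K_u-\int_u^t\PP_{r,t}\big[K_r\dot c_rK_r\big]dr,\qquad s\le u\le t.
\end{equation}
Finally, $\PP_{r,t}F(\psi)=\E F(\Phi_r)$, where $\Phi$ solves the backward equation
\begin{equation}\label{e:sde}
\Phi_r=\psi-\int_r^tb_u(\Phi_u)\,du+\int_r^tq_u\,dW_u^\eps
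\end{equation}
and $W^\eps$ is a standard Brownian motion in $X_\eps$. The coupling in Theorem \ref{t:main} is the case $s=0$, $t=\infty$, $\psi=0$.

\subsection{Estimates and convergence for the renormalised potential}\label{s:statements}

The following lemma takes the place of the FKG argument of \cite{HZ}. Its proof is that of \cite{RS}, adapted to the cosine.

\begin{lemma}\label{l:gin}
Let $z\ge0$. For all $t\ge s$ and $\psi,f\in X_\eps$,
\[
v_t(\psi)\ge v_t(0),\qquad K_t(\psi)(f,f)\le K_t(0)(f,f).
\]
\end{lemma}

\begin{proof}
Let $Y=e^{-v_t}$. Expanding the exponential in \eqref{e:vst} shows that $Y$ has nonnegative Fourier coefficients. Hence $Y(\psi)\le Y(0)$.

Write $Y(\psi)Y(f)$ using two independent copies $\zeta,\zeta'$, and apply $\cos a+\cos a'=2\cos\frac{a+a'}2\cos\frac{a-a'}2$. The fields $\zeta\pm\zeta'$ are independent and both have the law of $\sqrt2\zeta$. Expanding the exponential gives
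\[
Y(\psi)Y(f)=\sum_{n\ge0}\frac{(2z_s)^n}{n!}\int_{\Omega_\eps^n}h_n(\psi+f)\,h_n(\psi-f),
\]
where
\[
h_n(g)(x_1,\dots,x_n)=\EE_{c_t-c_s}\prod_{i=1}^n\cos\Big(\tfrac{\sqrt\beta}{2}(g+\sqrt2\zeta)_{x_i}\Big).
\]
The right-hand side is an inner product $\langle h(\psi+f),h(\psi-f)\rangle$. The case $f=0$ shows that $\|h(g)\|^2=Y(g)Y(0)$. By the Cauchy--Schwarz inequality,
\[
v_t(\psi+f)+v_t(\psi-f)-2v_t(\psi)\le2\big(v_t(f)-v_t(0)\big).
\]
Replace $f$ by $\lambda f$ and let $\lambda\to0$, using $\nabla v_t(0)=0$.
\end{proof}

We measure functions and bilinear forms at scale $L_t$ as follows. Let
\[
|f|_t=\max_y\big(|f_y|+L_t|\partial f_y|\big),\qquad \omega(r)=e^{-r}(1+r)^{-4}.
\]
Let $\cT_t(x)$ be the set of functions with $|f|_t\le1$ supported in $B(x,2L_t)$. For a symmetric bilinear form $K$, let $\|K\|_t$ be the smallest constant such that
\[
|K(f,g)|\le\|K\|_t\,\omega(|x-y|/L_t)\qquad\text{for all }x,y\in\Omega_\eps,\ f\in\cT_t(x),\ g\in\cT_t(y).
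\]
We also define
\[
K^\circ(f,g)=K(f,g)-K(fg,1).
\]
This form vanishes when $K$ is diagonal.

\begin{theorem}\label{t:hess}
Let $\beta\in(0,8\pi)$. There are $\delta_*>0$ and $C<\infty$, depending only on $\beta$, such that for all $\eps$, all $z\in\R$ and all $0\le s\le t\le1$ with $\delta_t\le\delta_*$,
\[
\sup_{\psi\in X_\eps}\|K_t(\psi)\|_t\le C\delta_t,\qquad \sup_{\psi\in X_\eps}\|K_t^\circ(\psi)\|_t\le C\delta_t^2 .
\]
\end{theorem}

For a weight $\rho>0$ on $\Omega_\eps$, put $|f|_{t,\rho}=\max_y\rho_y(|f_y|+L_t|\partial f_y|)$.

\begin{corollary}\label{c:drift}
Under the same assumptions, for all $\psi\in X_\eps$,
\begin{align}
\|q_t\nabla v_t(\psi)\|_\infty+|b_t(\psi)|_t&\lesssim\delta_tL_t^{-2}|\psi|_t,\label{e:lin}\\
|b_t(\psi)|_t&\lesssim\delta_tL_t^{-2}\big(1+\delta_t|\psi|_t\big).\label{e:bsharp}
\end{align}
If $\log\rho$ is $L_t^{-1}$-Lipschitz, then for all $\psi,\psi'\in X_\eps$,
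\begin{equation}\label{e:lip}
|b_t(\psi)-b_t(\psi')|_{t,\rho}\lesssim\delta_tL_t^{-2}|\psi-\psi'|_{t,\rho}.
\end{equation}
\end{corollary}

Given $z$, fix $t_*\in(0,1]$ with $|z|t_*^{\kappa/2}\le\delta_*$. For $\eps^2\le t_*$, the estimates above hold for all $t\le t_*$. We evaluate $v_{0,t}$ on functions on $\Omega$ by restricting them to the lattice.

\begin{theorem}\label{t:conv}
Let $\beta\in(0,8\pi)$, $z\in\R$, $t\in(0,t_*]$ and $\psi\in C^1(\Omega)$. Then $v_{0,t}(\psi)-v_{0,t}(0)$ converges as $\eps\to0$.
\end{theorem}

\subsection{Bounds on the Hessian: Proof of Theorem \ref{t:hess}}\label{s:hess}

We begin with some properties of the norms. Let $(x_i)$ be a maximal $L_t$-separated subset of $\Omega_\eps$. Normalising the functions $(2-|\cdot-x_i|/L_t)_+$ gives a partition of unity $(\chi_i)$ with $\chi_i\in C\cT_t(x_i)$. Hence, for all $f$ and $g$,
\begin{equation}\label{e:star}
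|K(f,g)|\le\|K\|_t\sum_{i,j}\omega(|x_i-x_j|/L_t)\,|\chi_if|_t\,|\chi_jg|_t .
\end{equation}
The polynomial factor in $\omega$ ensures that
\[
\sum_k\omega(|x-x_k|/L_t)\,\omega(|x_k-y|/L_t)\lesssim\omega(|x-y|/L_t).
\]
By \eqref{e:A1} and \eqref{e:star}, the bound defining $\|K\|_t$ thus remains true, up to a constant, if an element of $\cT_t(x)$ is replaced by $L_t^2p_u(x,\cdot)$ or $L_t^3\partial_xp_u(x,\cdot)$ with $u\in[t/2,t]$. Since
\[
(K\dot c_tK)(f,g)=\int K(f,q_t(y,\cdot))\,K(q_t(y,\cdot),g)\,dy,
\]
it follows that
\begin{equation}\label{e:prod}
\|K\dot c_tK\|_t\lesssim L_t^{-2}\|K\|_t^2 .
\end{equation}

Changing the sign of $z$ translates $v_t$ by the constant $\pi/\sqrt\beta$, so we may assume $z>0$. Fix $s\le T\le1$ and put
\[
M=\sup_{s\le t\le T}\ \sup_\psi\ \|K_t(\psi)\|_t/\delta_t .
\]
This is finite at fixed $\eps$. In the next three lemmas we assume $M\delta_T\le1$ and take $t\in[s,T]$. We write $\cT_t^+(x)$ for the set of functions with $|f|_t\le1$ supported in $B(x,12L_t)$.

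\begin{lemma}\label{l:neutral}
We have $\sup_\psi\|K_t^\circ(\psi)\|_t\lesssim M^2\delta_t^2$.
\end{lemma}

\begin{proof}
We claim that every symmetric form $A$ satisfies
\begin{equation}\label{e:marg}
\|A^\circ\|_t\lesssim\|A\|_r\qquad\text{for }r\le t.
\end{equation}
The form $K_s$ is diagonal, so $K_s^\circ=0$. Given the claim, \eqref{e:duh} and \eqref{e:prod} yield
\[
\|K_t^\circ(\psi)\|_t\lesssim\int_s^tM^2\delta_r^2L_r^{-2}\,dr\lesssim M^2\delta_t^2 .
\]

To prove \eqref{e:marg}, let $f\in\cT_t(x)$ and $g\in\cT_t(y)$, and use the partition of unity at scale $L_r$. Suppose first that $|x-y|\ge10L_t$. Then $fg=0$, and \eqref{e:star} gives
\[
|A^\circ(f,g)|\lesssim\|A\|_r\Big(\frac{L_t}{L_r}\Big)^4\omega\Big(\frac{|x-y|-8L_t}{L_r}\Big)\lesssim\|A\|_r\,\omega(|x-y|/L_t).
\]
If $|x-y|<10L_t$, then by polarisation it suffices to bound $A^\circ(f,f)$ for $f\in\cT_t^+(x)$. We have
\[
2A^\circ(f,f)=\sum_{i,j}\Big[2A(\chi_if,\chi_jf)-A(\chi_if^2,\chi_j)-A(\chi_i,\chi_jf^2)\Big].
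\]
Each summand is unchanged when a constant is added to $f$. In the $(i,j)$ summand, replace $f$ by $f-f_{x_i}$. With $d=|x_i-x_j|/L_r$, that summand is then bounded by
\[
C\|A\|_r\,\omega(d)(1+d)^2(L_r/L_t)^2.
\]
It vanishes unless $x_i$ or $x_j$ lies in $B(x,14L_t)$, and this ball contains $O((L_t/L_r)^2)$ of the centres. Summing proves \eqref{e:marg}.
\end{proof}

Next we solve the flow on constant fields. Let $u_t(\theta)=v_t(\theta)$ for $\theta\in\R$.

\begin{lemma}\label{l:const}
We have $L_t^2\|u_t'\|_\infty\lesssim\delta_t+M^2\delta_t^2$.
\end{lemma}

\begin{proof}
By translation invariance, $\nabla v_t(\theta)$ is the constant $u_t'(\theta)$, and $K_t(\theta)(h,1)=u_t''(\theta)\int h$. Therefore
\[
\operatorname{tr}(\dot c_tK_t(\theta))=\dot c_t(0,0)\,u_t''(\theta)+\int K_t^\circ(\theta)\big(q_t(y,\cdot),q_t(y,\cdot)\big)\,dy .
\]
By \eqref{e:star}, $|u_t''|\lesssim M\delta_tL_t^{-2}$. The same bound holds for $|u_t'|$, because $u_t$ is periodic. Thus \eqref{e:pol} and Lemma \ref{l:neutral} give
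\[
\partial_tu_t=\tfrac12\dot c_t(0,0)\,u_t''+E_t,\qquad \|E_t\|_\infty\lesssim M^2\delta_t^2L_t^{-4}.
\]

On the circle of length $2\pi/\sqrt\beta$, the derivative of the heat kernel of variance $\sigma$ has $L^1$ norm at most $C(1+\sigma^{-1/2})e^{-\beta\sigma/2}$. For $\sigma=(c_t-c_r)(0,0)$, the estimates \eqref{e:A1} and \eqref{e:A2} show that
\[
\sigma\gtrsim(t-r)L_t^{-2},\qquad e^{-\beta\sigma/2}\lesssim(L_r/L_t)^{2-\kappa}.
\]
The homogeneous solution with initial value $u_s$ is $-z_t\cos(\sqrt\beta\theta)$. By Duhamel's formula,
\[
\|u_t'\|_\infty\lesssim z_t+M^2z^2L_t^{\kappa-2}\int_s^t\Big(1+\frac{L_t}{\sqrt{t-r}}\Big)L_r^{\kappa-2}\,dr\lesssim L_t^{-2}\big(\delta_t+M^2\delta_t^2\big).\qedhere
\]
\end{proof}

The third lemma passes from the oscillation of the gradient under constant shifts to its derivative. Set
\[
\osc_t(\psi,h)=\sup_{\theta\in\R}\big|\big(\nabla v_t(\psi+\theta)-\nabla v_t(\psi),h\big)\big|.
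\]

\begin{lemma}\label{l:interp}
For every $\lambda>0$ there is $C_\lambda$ such that, for $t\ge2L_s^2$, $\psi\in X_\eps$ and $h\in\cT_t^+(x)$,
\[
|K_t(\psi)(h,1)|\le C_\lambda\osc_t(\psi,h)+\lambda M\delta_t+CM^2\delta_t^2 .
\]
\end{lemma}

\begin{proof}
Let $\Gamma=c_t-c_{t/2}$, and note that $\Gamma1$ is a constant of order $t=L_t^2$. For $R\ge1$ put
\[
g=(\Gamma1)^{-1}\mathbf 1_{B(x,RL_t)},\qquad\chi=\Gamma g.
\]
By \eqref{e:A1} and \eqref{e:star}, at every field,
\begin{equation}\label{e:chi}
|K_t(h,1-\chi)|\lesssim e^{-R/4}M\delta_t,\qquad (g,\Gamma g)+|K_t(\chi,\chi)|\lesssim R^2 .
\end{equation}
Let $\theta>0$. The first bound implies
\[
\big|\big(\nabla v_t(\psi+\theta\chi)-\nabla v_t(\psi),h\big)\big|\le\osc_t(\psi,h)+C\theta e^{-R/4}M\delta_t .
\]
By the mean value theorem and \eqref{e:chi} again, there is $\theta'\in[0,\theta]$ with
\begin{equation}\label{e:mvt}
|K_t(\psi+\theta'\chi)(h,1)|\le\theta^{-1}\osc_t(\psi,h)+Ce^{-R/4}M\delta_t .
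\end{equation}

It remains to move from $\psi+\theta'\chi$ back to $\psi$. Let $F=K_{t/2}(\cdot)(h,1)$, so that $\|F\|_\infty\lesssim M\delta_t$. By \eqref{e:duh} and \eqref{e:prod},
\[
K_t(\cdot)(h,1)=\PP_{t/2,t}F+O(M^2\delta_t^2).
\]
The operator $\PP_{t/2,t}$ integrates against the probability measure proportional to
\[
\exp\big[-v_{t/2}(\phi)-\tfrac12\big(\phi-\psi,\Gamma^{-1}(\phi-\psi)\big)\big]d\phi.
\]
Differentiating in $\psi$ along $\chi=\Gamma g$ gives, with covariances taken under this measure,
\[
(\nabla\PP_{t/2,t}F,\chi)=\cov\big(F,(\phi,g)\big),\qquad \var\big((\phi,g)\big)=(g,\Gamma g)-K_t(\chi,\chi).
\]
By \eqref{e:chi}, $|(\nabla\PP_{t/2,t}F,\chi)|\lesssim RM\delta_t$ at every field. So replacing $\psi+\theta'\chi$ by $\psi$ in \eqref{e:mvt} costs at most $CR\theta M\delta_t+CM^2\delta_t^2$. Choose $R$ large and then $\theta$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:hess}]
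Assume $M\delta_T\le1$. We show that, for a constant $C_0\ge1$ and all $t\in[s,T]$,
\begin{equation}\label{e:boot}
\sup_\psi\|K_t(\psi)\|_t\le C_0D_t+\tfrac12M\delta_t,\qquad D_t=\delta_t+M^2\delta_t^2 .
\end{equation}
If $t\le2L_s^2$, then $L_t\asymp L_s$. In this case \eqref{e:boot} follows from \eqref{e:duh}, \eqref{e:star}, \eqref{e:prod} and the formula $K_s(\psi)(f,g)=\beta z_s\int\cos(\sqrt\beta\psi)fg$.

Let $t>2L_s^2$. On functions with disjoint supports we have $K_t=K_t^\circ$, and Lemma \ref{l:neutral} applies. By polarisation it remains to bound $K_t(\psi)(f,f)$ for $f\in\cT_t^+(x)$. Put $h=f^2/2\in\cT_t^+(x)$. By Lemma \ref{l:neutral},
\begin{equation}\label{e:ff}
K_t(\psi)(f,f)=2K_t(\psi)(h,1)+O(M^2\delta_t^2).
\end{equation}
Lemma \ref{l:const} gives $\osc_t(0,h)\lesssim D_t$. Lemma \ref{l:interp} at the zero field, followed by Lemma \ref{l:gin} and \eqref{e:ff}, then yields
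\[
K_t(\psi)(h,1)\le C_\lambda'D_t+\lambda M\delta_t\qquad\text{for every }\psi .
\]
The function $\theta\mapsto(\nabla v_t(\psi+\theta),h)$ has period $2\pi/\sqrt\beta$, and its derivative is $K_t(\psi+\theta)(h,1)$. The one-sided bound on this derivative implies
\[
\osc_t(\psi,h)\le\frac{2\pi}{\sqrt\beta}\big(C_\lambda'D_t+\lambda M\delta_t\big).
\]
We apply Lemma \ref{l:interp} once more, now at $\psi$ and with a parameter $\lambda'$:
\[
|K_t(\psi)(h,1)|\lesssim C_{\lambda'}\big(C_\lambda'D_t+\lambda M\delta_t\big)+\lambda'M\delta_t+M^2\delta_t^2 .
\]
Choosing first $\lambda'$ and then $\lambda$ small proves \eqref{e:boot}.

By \eqref{e:boot}, $M\le2C_0(1+M^2\delta_T)$. Hence $M\delta_T\le1/(4C_0)$ implies $M\le4C_0$. Let $\delta_*=1/(32C_0^2)$. As long as $\delta_T\le\delta_*$, the quantity $M\delta_T$ therefore avoids the interval $(1/(8C_0),1/(4C_0)]$.

For fixed $\eps,s,T$, this quantity equals $\sup_{t,\psi}(L_T/L_t)^\kappa\|K_t(\psi)\|_t$. It vanishes at $z=0$ and is continuous in $z$, since by periodicity $\psi$ ranges over a compact set. It follows that $M\le4C_0$ whenever $\delta_T\le\delta_*$. The bound on $K_t^\circ$ is now Lemma \ref{l:neutral}.
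\end{proof}

\begin{proof}[Proof of Corollary \ref{c:drift}]
Integrate $K_t$ along the segment from $\psi'$ to $\psi$, with a heat kernel or its spatial derivative in the first argument. Then \eqref{e:lip} follows from \eqref{e:star}, since $e^r\omega(r)$ is summable over the plane. The same argument with $\psi'=0$ gives \eqref{e:lin}, because $\nabla v_t(0)=0$.

For \eqref{e:bsharp}, let $\bar v_t(\psi)$ be the average of $v_t(\psi+\theta)$ over a period. Let $h$ be $L_t^2p_t(y,\cdot)$ or $L_t^3\partial_yp_t(y,\cdot)$. Since $|K_t(h,1)|\lesssim\delta_t$, we have
\[
|(\nabla v_t(\psi)-\nabla\bar v_t(\psi),h)|\lesssim\delta_t.
\]
The function $\theta\mapsto K_t(\psi+\theta)(fg,1)$ is the derivative of a periodic function, so its average is zero. Thus $\He\bar v_t$ is an average of $K_t^\circ$. As $\bar v_t$ is even, we obtain $|(\nabla\bar v_t(\psi),h)|\lesssim\delta_t^2|\psi|_t$.
\end{proof}

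\subsection{Convergence of the potential: Proof of Theorem \ref{t:conv}}

We compare $v_{0,t}$ with $v_{s,t}$. Since $\partial_sV_s=\frac12\operatorname{tr}(\dot c_s\He V_s)$, differentiating \eqref{e:vst} gives
\begin{equation}\label{e:ds}
\partial_sv_{s,t}=\frac{\beta z_s^2}{2}\iint\dot c_s(x,y)\,\PP_{s,t}G_{x,y}\,dx\,dy,\qquad G_{x,y}(\phi)=\sin(\sqrt\beta\phi_x)\sin(\sqrt\beta\phi_y).
\end{equation}
Here $\PP$ is the semigroup of the flow started at $s$. The observable $G_{x,y}$ is even, periodic and local. The next lemma shows that its expectation depends only weakly on the large scale field.

\begin{lemma}\label{l:local}
Fix $t\in(0,t_*]$ and a trigonometric polynomial $\psi_0$. Put $\ell=L_s$ and $\Lambda=\log(1/\ell)$. If $\ell$ is small enough, depending on $\beta,z,t,\psi_0$, and $|x-y|\le\ell\Lambda^2$, then
\[
\big|\PP_{s,t}G_{x,y}(\psi_0)-\PP_{s,t}G_{x,y}(0)\big|\le\ell^{\beta/4\pi-\kappa/2}.
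\]
\end{lemma}

\begin{proof}
Call a quantity \emph{negligible} if it is $O(\ell^N)$ for every $N$. All $o(1)$ terms refer to $\ell\to0$ and are uniform in $\eps\le\ell$. Fix an integer $J\ge24/\kappa^2$ and set
\[
R=\ell^{-(1-\kappa/8)/J},\qquad \ell_j=\ell R^j,\qquad t_j=\ell_j^2\qquad(0\le j\le J).
\]
Then $s\le t_0$, $t_J\le t$, $L_{t_j}=\ell_j$ and $\delta_{t_J}\lesssim R^{-3}$. Every power of $\Lambda$ is $R^{o(1)}$.

The functions $G_j=\PP_{s,t_j}G_{x,y}$ are even, periodic under constant shifts, and bounded by one. For a large constant $A$, define
\[
\cB_j=\big\{p_{t_j/4}g:\ |g|_{t_j}\le A(J+1-j)\Lambda^2\big\},\qquad O_j=\sup_{\psi\in\cB_j}|G_j(\psi)-G_j(0)|.
\]
We will prove that
\begin{equation}\label{e:contr}
O_{j+1}\le R^{-\beta/4\pi+o(1)}O_j+\text{negligible}.
\end{equation}

\emph{Step 1: Locality and moderate fields.}
Let $\rho_j=\exp[-(|\cdot-x|/\ell_j-\Lambda^2)_+]$. This weight equals one at $x$ and $y$. Solve \eqref{e:sde} from time $t_j$ with two initial conditions and the same noise. Since $|\cdot|_{r,\rho_j}$ increases with $r$, the bound \eqref{e:lip} and Gronwall's inequality give
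\begin{equation}\label{e:loc}
|G_j(\psi)-G_j(\psi')|\lesssim|\psi-\psi'|_{t_j,\rho_j}\qquad\text{for all }\psi,\psi'.
\end{equation}
Suppose next that \eqref{e:sde} starts at a time $t'\le t_*$ from a field with $|\psi|_{t'}\lesssim\Lambda^2$. By \eqref{e:lin}, Gronwall's inequality and Lemma \ref{l:gauss}, outside an event of negligible probability,
\begin{equation}\label{e:mod}
\sup_{\ell^2\le r\le t'}|\Phi_r|_r\lesssim\Lambda^2 .
\end{equation}
By the same lemma, outside such an event the noise $\int_{t_j}^{t'}q_r\,dW_r^\eps$ has the form $p_{t_j/4}\tilde\zeta$ with $|\tilde\zeta|_{t_j}\le\Lambda^2$.

In Steps 2--4 we fix $\psi\in\cB_{j+1}$ and write
\[
\Gamma=c_{t_{j+1}}-c_{t_j},\qquad \bar G(\psi)=\EE_\Gamma G_j(\psi+\zeta).
\]

\emph{Step 2: Removing the drift.}
Let $\Phi$ solve \eqref{e:sde} from $\psi$ at time $t_{j+1}$, so that $G_{j+1}(\psi)=\E G_j(\Phi_{t_j})$. Define
\[
a_r=\mathbf 1_{\{|\Phi_r|_r\le\Lambda^3\}}\mathbf 1_{B(x,\ell_{j+1}\Lambda^3)}\,q_r\nabla v_r(\Phi_r),\qquad
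\Phi'=\psi+\int_{t_j}^{t_{j+1}}q_r\,(dW_r^\eps-a_r\,dr).
\]
By \eqref{e:mod}, \eqref{e:lin} and \eqref{e:A1}, $|\Phi_{t_j}-\Phi'|_{t_j,\rho_j}$ is negligible outside an event of negligible probability. By \eqref{e:loc} we may therefore replace $\Phi_{t_j}$ by $\Phi'$.

By \eqref{e:lin}, $\|a_r\|_\infty\lesssim\delta_rL_r^{-2}\Lambda^3$. Hence
\[
\int_{t_j}^{t_{j+1}}\|a_r\|_2^2\,dr\lesssim\delta_{t_J}^2\Lambda^{12}R^2\le R^{-4+o(1)}.
\]
Girsanov's theorem and Pinsker's inequality show that the laws of $\Phi'$ and $\psi+\zeta$ are within $R^{-2+o(1)}$ in total variation. The drift in $\Phi'$ has the form $p_{t_j/4}g$ with $|g|_{t_j}\lesssim\delta_{t_J}\Lambda^3$. So both fields lie in $\cB_j$ outside an event of negligible probability. Thus
\begin{equation}\label{e:step2}
|G_{j+1}(\psi)-\bar G(\psi)|\le R^{-2+o(1)}O_j+\text{negligible}.
\end{equation}

\emph{Step 3: Constant shifts.}
Write $\|f\|_\Gamma^2=(f,\Gamma^{-1}f)$. The inequality $w/(1-e^{-w})\le1+w$ for $w>0$ and the spectral theorem give
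\begin{equation}\label{e:cm}
\|p_{t_j}g\|_\Gamma^2\le e^{t_j}\big(\|\partial g\|_2^2+3\ell_{j+1}^{-2}\|g\|_2^2\big).
\end{equation}
Let $g_0$ equal one on $B(x,\ell_j\Lambda^3)$, vanish outside $B(x,\ell_{j+1})$, and be an affine function of $\log|\cdot-x|$ in between. Since $\ell_j\Lambda^3/\eps\to\infty$,
\[
\|\partial g_0\|_2^2=\frac{2\pi+o(1)}{\log R},\qquad \ell_{j+1}^{-2}\|g_0\|_2^2\lesssim(\log R)^{-2}.
\]
Put $\chi=p_{t_j}g_0$. By \eqref{e:cm} there is $\sigma=(1-o(1))(2\pi)^{-1}\log R$ with $\sigma\|\chi\|_\Gamma^2\le1$. We can therefore write $\zeta=\zeta'+U\chi$, where $U$ is a centred normal variable of variance $\sigma$, independent of $\zeta'$.

The norm $|1-\chi|_{t_j,\rho_j}$ is negligible. By \eqref{e:loc}, uniformly in $\theta\in\R$,
\[
\bar G(\psi+\theta)=\E G_j(\psi+\zeta'+\theta+U)+\text{negligible}.
\]
Outside an event of negligible probability, $\psi+\zeta'+\theta'\in\cB_j$ for all $\theta'\in[0,2\pi/\sqrt\beta]$. Modulo $2\pi/\sqrt\beta$, the law of $\theta+U$ is within $Ce^{-\beta\sigma/2}$ of uniform in total variation. Conditioning on $\zeta'$, we obtain
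\begin{equation}\label{e:step3}
\sup_\theta|\bar G(\psi+\theta)-\bar G(\psi)|\le R^{-\beta/4\pi+o(1)}O_j+\text{negligible}.
\end{equation}

\emph{Step 4: Gradients.}
We can write $\psi=p_{t_j}g$ with $|g|_{t_{j+1}}\lesssim\Lambda^2$. Let $\chi'$ be a cutoff equal to one on $B(x,\ell_j\Lambda^3)$, supported in the ball of twice that radius, with $|\partial\chi'|\lesssim(\ell_j\Lambda^3)^{-1}$. Put
\[
f=p_{t_j}\big(\chi'(g-g_x)\big).
\]
By \eqref{e:loc}, $\bar G(\psi-g_x)-\bar G(f)$ is negligible. By \eqref{e:cm}, $n=\|f\|_\Gamma^2\le R^{-2+o(1)}$. Since $\bar G$ is even, the Cameron--Martin formula gives
\[
\bar G(f)-\bar G(0)=\EE_\Gamma\Big[\big(G_j(\zeta)-G_j(0)\big)\Big(e^{-n/2}\cosh\big((\zeta,\Gamma^{-1}f)\big)-1\Big)\Big].
\]
The second factor has $L^2$ norm $(\cosh n-1)^{1/2}\lesssim n$. Hence
\begin{equation}\label{e:step4}
|\bar G(\psi-g_x)-\bar G(0)|\le R^{-2+o(1)}O_j+\text{negligible}.
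\end{equation}

\emph{Step 5: Iteration.}
We combine \eqref{e:step2} at $\psi$ and at $0$ with \eqref{e:step3} and \eqref{e:step4}. As $\beta/4\pi<2$, this proves \eqref{e:contr}. Since $O_0\le2$ and $J$ is fixed,
\[
O_J\le\ell^{(1-\kappa/8)\beta/4\pi-o(1)}\le\ell^{\beta/4\pi-\kappa/4-o(1)}.
\]
Finally, start \eqref{e:sde} at time $t$ from $\psi_0$ or from $0$. By Step 1 and \eqref{e:lin}, if $A$ is large enough then $\Phi_{t_J}\in\cB_J$ outside an event of negligible probability. So both $\PP_{s,t}G_{x,y}(\psi_0)$ and $\PP_{s,t}G_{x,y}(0)$ are within $O_J$ of $G_J(0)$, up to a negligible error.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:conv}]
Let $w_{s,t}=v_{s,t}-v_{s,t}(0)$, and first let $\psi$ be a trigonometric polynomial. By \eqref{e:A1}, the pairs with $|x-y|>L_s\log^2(1/L_s)$ contribute negligibly to \eqref{e:ds}. Moreover, $z_s^2\lesssim L_s^{2\kappa-4}$, $\dot c_s\ge0$ and $\iint\dot c_s\le1$. For small $s$ and $\eps$, Lemma \ref{l:local} therefore gives
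\[
|w_{0,t}(\psi)-w_{s,t}(\psi)|\lesssim\int_0^sL_r^{\kappa/2-2}\,dr\lesssim L_s^{\kappa/2}.
\]
For fixed $s>0$, the activity $z_s$ converges as $\eps\to0$, and the field with covariance $c_t-c_s$ converges in law in $C(\Omega)$; see Appendix \ref{s:app}. By bounded convergence in \eqref{e:vst}, $w_{s,t}(\psi)$ converges. Hence $w_{0,t}(\psi)$ is Cauchy as $\eps\to0$.

By Theorem \ref{t:hess} and $\nabla v_{0,t}(0)=0$, the functions $w_{0,t}$ are Lipschitz on bounded subsets of $C^1(\Omega)$, uniformly in $\eps$. The general case follows by density.
\end{proof}

\section{Coupling to the Gaussian free field}\label{s:coupling}

From now on $s=0$, constants may depend on $\beta$, $z$ and $\gamma$, and we display the dependence on $\eps$ where it matters.

\subsection{Coupling of lattice fields}

As in \cite{BH,HZ}, all lattices are driven by a single cylindrical Brownian motion $W$ on $L^2(\Omega)$. The Fourier modes of $W^\eps$ with $|k|_\infty<\pi/\eps$ are taken to be those of $W$. The remaining modes, which exist only when $1/\eps$ is even, are taken independent of $W$. Define
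\begin{equation}\label{e:coupling}
\Phi_t^{\GFF_\eps}=\int_t^\infty q_r\,dW_r^\eps,\qquad
\Phi_t^{\SG_\eps}=\Phi_t^{\GFF_\eps}+\Phi_t^{\Delta_\eps},\qquad
\Phi_t^{\Delta_\eps}=-\int_t^\infty b_r(\Phi_r^{\SG_\eps})\,dr .
\end{equation}
At fixed $\eps$, the drift $b_r$ and its Lipschitz constant are $O_\eps(e^{-r})$. So \eqref{e:coupling} has a unique solution, adapted to the backward filtration. By \eqref{e:pol}, It\^o's formula and Girsanov's theorem, the law of $(\Phi_r^{\SG_\eps})_{r\ge t}$ has density
\begin{equation}\label{e:dens}
\exp\big[v_\infty(0)-v_t(\Phi_t)\big]
\end{equation}
with respect to the law of $(\Phi_r^{\GFF_\eps})_{r\ge t}$. In particular, $\Phi_0^{\SG_\eps}\sim\nu^{\SG_\eps}$. The fields in Theorem \ref{t:main} are the values of \eqref{e:coupling} at $t=0$.

\begin{theorem}\label{t:diff}
There are random variables $\Xi_\eps$ and a constant $c>0$ with $\sup_\eps\E e^{c\Xi_\eps^2}<\infty$ such that
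\[
\|\Phi_0^{\Delta_\eps}\|_{C^\gamma(\Omega_\eps)}\le\Xi_\eps,\qquad
\max_{\Omega_\eps}|\Phi_0^{\Delta_\eps}-\Phi_t^{\Delta_\eps}|\le L_t^\kappa\,\Xi_\eps\quad\text{for }t\le t_* .
\]
\end{theorem}

\subsection{Convergence of lattice fields}

\begin{theorem}\label{t:sdeconv}
For every $t>0$, the interpolated field $\Phi_t^{\Delta_\eps}$ converges in probability in $C^1(\Omega)$ as $\eps\to0$. The limit $\Phi_t^\Delta$ is a function of $W$.
\end{theorem}

\section{Proofs of the main results}

We may assume $\eps^2\le t_*$, since for each of the finitely many other values of $\eps$ the difference field is deterministically bounded.

We first bound the density \eqref{e:dens}. By Lemma \ref{l:gin}, $v_t$ attains its minimum at $0$ if $z\ge0$, and at $\pi/\sqrt\beta$ if $z<0$. Theorem \ref{t:hess} then gives, for $t\in(0,t_*]$,
\begin{equation}\label{e:quad}
0\le v_t(\psi)-\min v_t\le C_t\big(1+|\psi|_t^2\big).
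\end{equation}
By Jensen's inequality, $v_\infty(0)\le\E v_t(\Phi_t^{\GFF_\eps})\le\min v_t+C_t'$. Thus the density \eqref{e:dens} is at most $e^{C_t'}$, uniformly in $\eps$. This is all we need from the scales at which the effective activity is large.

\subsection{Estimates on the difference field: Proof of Theorem \ref{t:diff}}

We drop $\eps$ from the notation. Set
\[
I=\int_0^{t_*}\delta_rL_r^{-2}|\Phi_r^{\SG}|_r\,dr,\qquad N=|\Phi_{t_*}^\Delta|_{t_*}.
\]
For $t\le t_*$, \eqref{e:coupling} and \eqref{e:lin} give
\[
|\Phi_t^{\SG}|_t\le|\Phi_t^{\GFF}|_t+N+C\int_t^{t_*}\delta_rL_r^{-2}|\Phi_r^{\SG}|_r\,dr .
\]
By Gronwall's inequality,
\[
I\lesssim N+\int_0^{t_*}\delta_rL_r^{-2}|\Phi_r^{\GFF}|_r\,dr .
\]
By Lemma \ref{l:gauss}, $|\Phi_r^{\GFF}|_r$ has sub-Gaussian norm $O(\log(e/L_r))$. Moreover, $N\le|\Phi_{t_*}^{\SG}|_{t_*}+|\Phi_{t_*}^{\GFF}|_{t_*}$ has bounded sub-Gaussian norm, because the density \eqref{e:dens} is bounded. Hence $I$ has bounded sub-Gaussian norm too. We take $\Xi=C(1+N+I)$.

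By \eqref{e:bsharp},
\[
\|\Phi_0^\Delta-\Phi_t^\Delta\|_\infty\lesssim\delta_t(1+I).
\]
This is the second claim. With $t=t_*$ it also bounds $\|\Phi_0^\Delta\|_\infty$. For lattice points $x,y$ at distance $d\ge\eps$, the same estimate gives
\[
|\Phi_0^\Delta(x)-\Phi_0^\Delta(y)|\lesssim Nd+\int_0^{t_*}\delta_rL_r^{-2}\big(1+\delta_r|\Phi_r^{\SG}|_r\big)\min(1,d/L_r)\,dr .
\]
Recall that $\gamma\le\kappa$ and $\gamma<1$. Splitting the integral at $r=d^2$ shows that
\[
\int_0^{t_*}\delta_rL_r^{-2}\min(1,d/L_r)\,dr\lesssim d^\gamma.
\]
Also $\delta_r\min(1,d/L_r)\lesssim d^\gamma$. So the increment is at most $C(1+N+I)d^\gamma$. \qed

\subsection{Convergence of the lattice fields: Proofs of Theorems \ref{t:sdeconv} and \ref{t:main}}

\begin{proof}[Proof of Theorem \ref{t:sdeconv}]
Fix $\tau\in(0,t_*]$, and put $w_t^\eps=v_t-v_t(0)$. We claim that, for $t\ge\tau$, these functions converge pointwise on $C^1(\Omega)$. We also claim that their first two derivatives are bounded on bounded subsets of $C^1(\Omega)$, uniformly in $\eps$ and $t\ge\tau$.

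For $t\le t_*$ this is contained in Theorems \ref{t:hess} and \ref{t:conv}. For $t>t_*$, let $\tilde v=v_{t_*}-\min v_{t_*}$. Up to an additive constant,
\[
v_t(\psi)=-\log\EE_{c_t-c_{t_*}}e^{-\tilde v(\psi+\zeta)}.
\]
On bounded sets, the expectation is bounded below by \eqref{e:quad} and Jensen's inequality. Its first two derivatives are bounded there, since $\tilde v\ge0$ has bounded Hessian and $\nabla\tilde v(0)=0$. It converges by bounded convergence. This proves the claim.

Pointwise convergence and the bound on second derivatives imply convergence of the directional derivatives. Now
\[
b_t^\eps(\psi)(y)=\big(\nabla w_t^\eps(\psi),\dot c_t^\eps(y,\cdot)\big).
\]
The interpolated kernels $\dot c_t^\eps$ converge in every $C^k(\Omega^2)$, with norms $O_{k,\tau}(e^{-t})$. Hence $b_t^\eps$ converges pointwise to a map $b_t^0\colon C^1(\Omega)\to C^1(\Omega)$. On each bounded set, all these maps and their Lipschitz constants are $O(e^{-t})$.

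The processes $(\Phi_t^{\GFF_\eps})_{t\ge\tau}$ converge in probability in $\mathcal C=C([\tau,\infty],C^1(\Omega))$ to a process $\Phi^{\GFF}$ that is a function of $W$. Since \eqref{e:dens} is bounded, the processes $(\Phi_t^{\SG_\eps})_{t\ge\tau}$ are tight in $\mathcal C$. Consider any joint limit in law of two subsequences together with $W$. By dominated convergence, both limiting processes solve
\[
\Phi_t=\Phi_t^{\GFF}-\int_t^\infty b_r^0(\Phi_r)\,dr,\qquad t\ge\tau .
\]
By Gronwall's inequality, this equation has at most one solution in $\mathcal C$. So every such joint limit is concentrated on the diagonal. For a tight sequence in a Polish space, this implies convergence in probability \cite[Lemma 1.1]{GK}. The limit is the unique solution of the equation, and hence a function of $W$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
The bound \eqref{e:main} is part of Theorem \ref{t:diff}. By the second estimate there and Theorem \ref{t:sdeconv}, $\Phi_t^\Delta$ is Cauchy in probability in $C(\Omega)$ as $t\to0$. Call its limit $\Phi^\Delta$. Letting first $\eps\to0$ and then $t\to0$ shows that $\max_{\Omega_\eps}|\Phi_0^{\Delta_\eps}-\Phi^\Delta|\to0$ in probability. Fatou's lemma transfers \eqref{e:main} to $\Phi^\Delta$.

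Interpolation does not increase $L^2$ norms, so the same two limits give $\Phi_0^{\Delta_\eps}\to\Phi^\Delta$ in $L^2(\Omega)$ in probability. Finally, $\Phi_0^{\GFF_\eps}$ converges in $H^{-a}(\Omega)$ by Appendix \ref{s:app}.
\end{proof}

\section{Convergence of the maximum}

We use the following statement about the free field. It is the case $z=0$ of the main theorems of \cite{BH,H}, which build on \cite{BDZ,BL}.

\begin{theorem}[\cite{BH,H}]\label{t:gff}
The variables $\max_{\Omega_\eps}\Phi^{\GFF_\eps}-m_\eps$ are tight. There is a random measure $Z^{\GFF}$ with $0<Z^{\GFF}(\Omega)<\infty$ a.s.\ such that $\eta^\eps_{r_\eps}(\Phi^{\GFF_\eps})\to\mathrm{Cox}(Z^{\GFF})$ in law whenever $r_\eps\to0$ and $r_\eps/\eps\to\infty$.
\end{theorem}

For $g\in C(\Omega)$, let $\tau_g$ move each atom $(x,h)$ of a point measure to $(x,h+g(x))$. For deterministic $g$, it maps $\mathrm{Cox}(Z)$ to $\mathrm{Cox}(e^{\alpha g}Z)$.

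\begin{lemma}\label{l:shift}
Let $g^\eps\in X_\eps$ and $g\in C(\Omega)$ be random, with $\max_{\Omega_\eps}|g^\eps-g|\to0$ in probability. Then, for every $F\in C_c(\Omega\times\R)$,
\[
\big\langle\eta^\eps(\Phi^{\GFF_\eps}+g^\eps)-\tau_g\eta^\eps(\Phi^{\GFF_\eps}),F\big\rangle\to0\qquad\text{in probability.}
\]
\end{lemma}

\begin{proof}
Fix $H>0$ and let $S=\{x:\Phi_x^{\GFF_\eps}\ge m_\eps-H\}$. The Gaussian tail bound gives $\E|S|\lesssim_H(\log1/\eps)^{3/2}$. So $|S|\le(\log1/\eps)^2$ with probability tending to one.

Let $r_-=\eps^{3/4}$ and $r_+=\eps^{1/4}$. Every $r_+$-local maximum is an $r_-$-local maximum. By Theorem \ref{t:gff}, the numbers of maxima of the two kinds in $S$ have the same finite limit in law. Hence, with probability tending to one, the $r_-$-local maxima in $S$ are $r_+$-separated.

Starting from any point of $S$, move repeatedly to the highest point within distance $r_-$. This reaches an $r_-$-local maximum in at most $|S|$ steps. Thus, with probability tending to one, $S$ consists of a tight number of clusters of diameter $o(\sqrt\eps)$, at mutual distances much larger than $\sqrt\eps$.

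Suppose that $F$ is supported in $\Omega\times[-H',\infty)$ and that $H\ge H'+\|g\|_\infty+1$. Then, with probability tending to one, the only atoms of either process that contribute come from the maximisers of the respective field on the clusters. On each cluster, the positions and heights of the two atoms differ by $o(1)$, since $g$ is uniformly continuous. Letting $H\to\infty$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:max}]
Regard $W$ as the sequence of its real Fourier coordinates. Let $(\eta,W)$ be a subsequential limit in law of $(\eta^\eps(\Phi^{\GFF_\eps}),W)$. By the law of large numbers, the weak limit
\[
Z=\lim_{n\to\infty}\alpha e^{-\alpha n}\,\eta(\,\cdot\times[-n,\infty))
\]
recovers the measure $Z'$ from any process of the form $\mathrm{Cox}(Z')$. In particular, $Z$ has the law of $Z^{\GFF}$.

Let $\xi$ be a finite linear combination of increments of the coordinates of $W$. Tilting the probability measure by $e^\xi/\E e^\xi$ shifts $\Phi^{\GFF_\eps}$ by a deterministic function, which converges uniformly to a trigonometric polynomial $g$. By Lemma \ref{l:shift}, under the tilted measure $\eta$ has the law of $\mathrm{Cox}(e^{\alpha g}Z^{\GFF})$.

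The variables $e^\xi$ span a dense subspace of $L^2(\sigma(W))$. This has two consequences. First, the law of $(\eta,W)$ is determined, so no subsequence is needed. Second, for $0\le F\in C_c(\Omega\times\R)$ and bounded measurable $Q$, the identity
\[
\E\Big[e^\xi\,Q(Z)\Big(e^{-\langle\eta,F\rangle}-\exp\Big(-\int(1-e^{-F})\,Z(dx)\,e^{-\alpha h}dh\Big)\Big)\Big]=0
\]
remains true when $e^\xi$ is replaced by any bounded function of $W$. Thus, conditionally on $(Z,W)$, the process $\eta$ is Poisson with intensity $Z(dx)\otimes e^{-\alpha h}dh$.

The field $\Phi^\Delta$ is a measurable function of $W$. By Lusin's theorem, $(\eta^\eps(\Phi^{\GFF_\eps}),\Phi^\Delta)$ therefore converges in law to $(\eta,\Phi^\Delta)$. Theorem \ref{t:main} and Lemma \ref{l:shift} now give
\[
\eta^\eps(\Phi^{\SG_\eps})\to\tau_{\Phi^\Delta}\eta\quad\text{in law}.
\]
The limit is $\mathrm{Cox}(Z^{\SG})$ with $Z^{\SG}=e^{\alpha\Phi^\Delta}Z$.

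The centred maximum is tight by \eqref{e:main} and Theorem \ref{t:gff}. Hence, for every $h\in\R$,
\[
\mathbb P\Big(\max_{\Omega_\eps}\Phi^{\SG_\eps}-m_\eps\le h\Big)\to\E\exp\big(-\alpha^{-1}e^{-\alpha h}Z^{\SG}(\Omega)\big).
\]
This is the asserted law.
\end{proof}

\appendix

\section{Covariance estimates}\label{s:app}

For $0\le t\le1$ and $k\ge0$, the lattice heat kernel satisfies the standard bounds
\begin{equation}\label{e:A1}
|\partial^kp_t(x,y)|\lesssim_kL_t^{-2-k}e^{-2|x-y|/L_t},\qquad p_t(x,x)\gtrsim L_t^{-2}.
\end{equation}
To see this, note that the symbol $\lambda_\eps(\xi)$ of $-\Delta$ on $\eps\mathbb Z^2$ is comparable to $|\xi|^2$ on $[-\pi/\eps,\pi/\eps]^2$. Shifting one coordinate of $\xi$ by $\pm3i/L_t$ lowers the real part of $t\lambda_\eps$ by at most a constant, because $\eps,\sqrt t\le L_t$. This gives \eqref{e:A1} on $\eps\mathbb Z^2$ with decay rate $3/\sqrt2>2$. The torus kernel is the sum over periodic images.

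Furthermore, for $0\le t\le1$,
\begin{equation}\label{e:A2}
c_t(0,0)=\frac1{2\pi}\log\frac{L_t}{\eps}+O(1),
\end{equation}
and for fixed $t>0$ the difference $c_t(0,0)-\frac1{2\pi}\log\frac1\eps$ converges as $\eps\to0$; see \cite[Lemma 2.3]{BH}.

Since $\lambda_\eps(k)\to|k|^2$ and $\lambda_\eps(k)\gtrsim|k|^2$, dominated convergence in Fourier space gives the convergence statements used above:
\begin{itemize}
\item The interpolated kernels $\dot c_t^\eps$ converge smoothly for $t>0$.
\item The fields $\Phi_0^{\GFF_\eps}$ converge in mean square in $H^{-a}(\Omega)$ for every $a>0$.
\item For $\tau>0$, the fields $\Phi_t^{\GFF_\eps}$ converge in mean square in every Sobolev space, uniformly in $t\ge\tau$ by Doob's inequality.
\end{itemize}

\begin{lemma}\label{l:gauss}
Let $t\le1$, and let $\zeta$ be a centred Gaussian field on $\Omega_\eps$ whose covariance is at most $c_\infty-c_{t/2}$ as a quadratic form. Then, for $u\ge1$,
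\[
\mathbb P\big(|\zeta|_t\ge Cu\log(e/L_t)\big)\le e^{-u^2}.
\]
The same bound holds for $\sup_{t\le r\le\min(2t,t')}\big|\int_r^{t'}q_w\,dW_w^\eps\big|_t$, for any $t'\ge t$.
\end{lemma}

\begin{proof}
By \eqref{e:A1}, $\E|\partial^k\zeta_x|^2\lesssim L_t^{-2k}\log(e/L_t)$ for $k\le3$. Let $Y$ be the maximum of $|\zeta|+L_t|\partial\zeta|$ on a square of side $L_t$. By the discrete Sobolev inequality, $Y^2$ is at most a constant times the average of $\sum_{k\le3}L_t^{2k}|\partial^k\zeta|^2$ over a comparable square. Jensen's inequality then gives $\E\exp(cY^2/\log(e/L_t))\le2$. A union bound over $O(L_t^{-2})$ squares proves the first claim. For the second, apply Doob's maximal inequality to the submartingale $\exp(cY^2/\log(e/L_t))$ before taking the union bound.
\end{proof}

\end{document}
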